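\documentclass{amsart}
\usepackage{amssymb}
\title[LLN for locally dependent matrices without symmetry]{A law of large numbers for locally dependent random matrices without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Assumption}[subsubsection]{Assumption}
\newtheorem{Lemma}[subsubsection]{Lemma}

\newcommand{\norm}[1]{{\Vert#1\Vert}}
\newcommand{\one}{{\mathbf{1}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\NNN}{{\mathcal{N}}}
\newcommand{\TTT}{{\mathcal{T}}}
\newcommand{\GGG}{{\mathcal{G}}}
\newcommand{\EEE}{{\mathcal{E}}}
\newcommand{\HS}{{\mathrm{HS}}}
\newcommand{\ii}{{\mathrm{i}}}
\DeclareMathOperator{\Tr}{Tr}
\begin{document}

\begin{abstract}
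We study square random matrices in which each entry may depend on a bounded number of others, placed anywhere in the matrix. We assume no symmetry, stationarity or density, and only a weak nondegeneracy of the covariance. We prove a law of large numbers for the complex eigenvalues, with a Brown measure as limit. In particular the elliptic law extends to dependent entries. The main step is a lower bound, with the optimal exponent, on all singular values of the shifted matrix. It is proved by integration by parts.
\end{abstract}
\maketitle

\section{Introduction}
For hermitian random matrices the effect of local dependence is well understood. Anderson and Zeitouni \cite{AZ} found the limiting distribution of eigenvalues when distant entries are independent. The limit is determined by the covariances, and its Stieltjes transform is algebraic. Their law of large numbers has since been extended to dependence of infinite range \cite{BMP}, and refined down to the scale of the eigenvalue spacing \cite{AEK,EKS}.

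For a matrix $X$ without symmetry, moments no longer determine the eigenvalues. Following Girko \cite{Gi}, one must also show that $X/\sqrt N-z$ has no extremely small singular values; see \cite{BC} for a survey. The proofs of the circular law \cite{Bai,TV} and of the elliptic law \cite{Gi2,Na,NO} do this in one of two ways. Either the entries have densities, or a row stays random when the rest of the matrix is fixed, so that a Littlewood--Offord estimate applies. A finite-range dependent field need offer neither. Its entries may be discrete, and each may be a function of its neighbors. If moreover the entry at $(i,j)$ is tied to entries near $(j,i)$, as in \cite{AZ}, then every row is tied to every other row.

Here we prove the law of large numbers under an arbitrary pattern of dependence of bounded degree. The eigenvalues converge to the Brown measure of the limit in $*$-moments (Theorem~\ref{thm:LLN}), and their distribution depends asymptotically only on the covariances (Theorem~\ref{thm:Univ}). Both results follow from the estimate $s_k\geq kN^{-1-\epsilon}$ for the $k$-th smallest singular value of $X/\sqrt N-z$ (Theorem~\ref{thm:Sing}).

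A concrete case is the following. Let $Y$ be a symmetric matrix of independent signs, and put $X_{ij}=Y_{i-1,j}+2Y_{i,j-1}$. This is a filtered Wigner matrix as in \cite{AZ}, except that the filter lacks the mirror symmetry required there. The matrix $X$ is discrete and not symmetric, no two of its rows are independent, and its covariance operator annihilates about half of all directions. Theorem~\ref{thm:Filter} shows that its eigenvalues have a limit, gives equations for the limit, and shows that its Cauchy transform is semi-algebraic.

Several other kinds of dependence have been treated in the nonhermitian setting. These include dependence within independent rows \cite{Ad}, exchangeable entries \cite{ACW}, and independent blocks \cite{NO2}. Inhomogeneous matrices built from independent entries or independent pairs are studied in \cite{Cook,CHNR,HS}. Convergence to the Brown measure for polynomials in independent matrices was recently proved for Gaussian entries \cite{CKMYZ} and for entries with bounded densities \cite{Han}.

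The nearest result is that of Alt and Kr\"uger \cite{AK}, who prove global and local laws for matrices with decaying correlations. They require correlations to decay in a product metric on rows and columns, which in effect excludes elliptic correlation. They also require the variance of $v^*Xu$ to be bounded below for all unit vectors $u,v$. Finally, they take a lower bound on the smallest singular value as a hypothesis, and verify it when each entry has a conditional density given all the others. We remove the first and third requirements and weaken the second. On the other hand, they allow dependence of infinite range and obtain a local law, which we do not.

Our proof uses no Littlewood--Offord estimate and no stability analysis of a Dyson equation. We integrate by parts only at those entries where the resolvent is of moderate size. By Markov's inequality these are most entries, so no delocalization estimate is needed. Several ingredients are borrowed. Integration by parts for dependent variables goes back to Stein \cite{St}, and for resolvents to \cite{KKP}. Bounding spectral measures by integration by parts is familiar from free probability \cite{BM}. Proposition~\ref{prop:Count} is a probabilistic counterpart of the a priori bounds for the matrix Dyson equation in \cite{AEK}. Section~\ref{sec:Vectors} adapts the compressible vectors of \cite{RV}, and uses the shift $z\ne0$ in the spirit of \cite{Cook}.

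Section~\ref{sec:Form} contains the assumptions and theorems, and Section~\ref{sec:Tools} collects notation and tools. Section~\ref{sec:Vectors} studies singular vectors. Section~\ref{sec:Count} counts small singular values, and Section~\ref{sec:Least} excludes the smallest ones. Section~\ref{sec:LLN} deduces the law of large numbers, and Section~\ref{sec:Filter} treats filtered matrices.

\section{Formulation of the main results}\label{sec:Form}

\subsection{The model}
For each $N$ let $X=X^{(N)}$ be an $N$-by-$N$ random matrix with complex entries. A {\em site} is a pair $(i,j)\in\{1,\dots,N\}^2$. We write $\norm{\cdot}$ for Euclidean and operator norms, and $\norm{\cdot}_\HS$ for the Hilbert--Schmidt norm.

\begin{Assumption}\label{ass}$\;$
\begin{enumerate}
\item[(I)] $\E X_{ij}=0$, and $\sup_N\max_{i,j}\E|X_{ij}|^k<\infty$ for every $k$.
\item[(II)] For each $N$ there is a graph on the sites, with degrees bounded independently of $N$, such that the entries in two disjoint sets of sites are independent whenever no edge joins the two sets.
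\item[(III)] For each $\delta>0$ there are $c>0$ and sets $\TTT_N\subset\CC^N$ with $|\TTT_N|\leq e^{\delta N}$ such that, for every $L>0$ and all $N\geq N_0(\delta,L)$,
$$\E|v^*Xu|^2\geq c$$
whenever $u$ and $v$ lie in the unit ball of $\CC^N$, have coordinates of modulus at most $L/\sqrt N$, and are at distance at least $\delta$ from $\TTT_N$.
\end{enumerate}
\end{Assumption}

\subsubsection{Remarks}\label{rem:Model}
(i) The graph in (II) is arbitrary. In \cite{AZ} it joins $(i,j)$ to the sites near $(i,j)$ and near $(j,i)$. For hermitian matrices, dependence not governed by distance was considered in \cite{SS}.
(ii) If $\E|v^*Xu|^2\geq c\norm u^2\norm v^2$ for all $u,v$, then (III) holds with $\TTT_N=\{0\}$. In general (III) lets the variance vanish on a set of vectors of small entropy.
(iii) For two random matrices put
$$d(X,X')=\frac1{N^2}\sum_{\text{sites }p,q}\Big(\big|\E X_p\overline{X_q}-\E X'_p\overline{X'_q}\big|+\big|\E X_pX_q-\E X'_pX'_q\big|\Big).$$
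If $d(X,X')\to0$, then (III) passes from $X$ to $X'$, since the two variances in question differ by at most $L^4d(X,X')$.

\subsection{The Brown measure}
Let $\mu_N$ be the empirical distribution of the eigenvalues of $X/\sqrt N$. Let $x$ be an element of a von Neumann algebra with faithful normal tracial state $\tau$. Its {\em Brown measure} $\mu_x$ is the compactly supported probability measure on $\CC$ such that
\begin{equation}\label{eq:Brown}
\int\log|\lambda-z|\,\mu_x(d\lambda)=\lim_{\eta\downarrow0}\tfrac12\,\tau\log(|x-z|^2+\eta^2)\qquad(z\in\CC);
\end{equation}
see \cite[Chap.~11]{MS}. We say that $X/\sqrt N$ {\em converges in $*$-moments} to $x$ if $\E N^{-1}\Tr P(X/\sqrt N,X^*/\sqrt N)\to\tau P(x,x^*)$ for every noncommutative polynomial $P$.

The main results are as follows.

\begin{Theorem}\label{thm:LLN}
Let Assumption~\ref{ass} hold, and let $X/\sqrt N$ converge in $*$-moments to $x$. Then $\mu_N$ converges weakly in probability to $\mu_x$.
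\end{Theorem}

\begin{Theorem}\label{thm:Univ}
Let $X$ and $X'$ satisfy Assumption~\ref{ass}, with $d(X,X')\to0$. Let $\mu_N'$ be defined for $X'$ as $\mu_N$ is for $X$. Then $\int\phi\,d\mu_N-\int\phi\,d\mu_N'\to0$ in probability for every bounded continuous $\phi$.
\end{Theorem}

\begin{Theorem}\label{thm:Sing}
Let Assumption~\ref{ass} hold. Fix $z\neq0$ and $\epsilon>0$, and let $s_1\leq\dots\leq s_N$ be the singular values of $X/\sqrt N-z$. Then
$$\PP\big(s_k\geq kN^{-1-\epsilon}\text{ for }k=1,\dots,N\big)\to1.$$
\end{Theorem}

\subsection{Filtered matrices}\label{sub:Filter}
Let $-1<\rho\leq1$. Let $Y$ be a real matrix satisfying (I) and (II), with
\begin{equation}\label{eq:Ycov}
\E Y_{ij}Y_{kl}=\delta_{ik}\delta_{jl}+\rho\,\delta_{il}\delta_{jk}\qquad(i\neq j,\ k\neq l).
\end{equation}
Let $h:\ZZ^2\to\CC$ be finitely supported and not identically zero. Put
$$X_{ij}=\sum_{k,l=1}^Nh(i-k,l-j)Y_{kl},\qquad \hat h(\xi,\zeta)=\sum_{a,b}h(a,b)\xi^a\zeta^b\quad(\xi,\zeta\in S^1).$$
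The filtered Wigner matrices of \cite{AZ} arise when $Y$ is a Wigner matrix, so that $\rho=1$, and $h$ is real with $h(-a,-b)=h(b,a)$. We impose no such condition on $h$.

Let $y_1,y_2$ be standard semicircular elements and $w$ a Haar unitary, all $*$-free. Put
\begin{equation}\label{eq:x}
y=\sqrt{\tfrac{1+\rho}2}\,y_1+\ii\sqrt{\tfrac{1-\rho}2}\,y_2,\qquad x=\sum_{a,b}h(a,b)\,w^ayw^b.
\end{equation}

\begin{Theorem}\label{thm:Filter}
In the setting of \S\ref{sub:Filter}, suppose that $|\rho|<1$, or that $\rho=1$ and $\hat h(\xi,\bar\xi)$ does not vanish identically. Then $\mu_N$ converges weakly in probability to $\mu_x$. The Cauchy transform $\int(z-\lambda)^{-1}\mu_x(d\lambda)$ agrees almost everywhere with a semi-algebraic function of $(\Re z,\Im z)$.
\end{Theorem}

\subsection{Remarks}$\;$

(i) Take $h=\one_{\{(0,0)\}}$ and $|\rho|<1$. Then $\mu_x$ is uniform on the ellipse with semi-axes $1+\rho$ and $1-\rho$ \cite{BL}. So the elliptic law holds for every real matrix satisfying (I), (II) and \eqref{eq:Ycov}.

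(ii) For an example, take symmetric signs $\varepsilon_{ij}$ such that the pairs $(\varepsilon_{ij},\varepsilon_{ji})$, $i\leq j$, are independent, with correlation $\rho_0$ when $i<j$. Put $Y_{ij}=\varepsilon_{ij}(2+\varepsilon_{i+1,j+1})/\sqrt5$. Then \eqref{eq:Ycov} holds with $\rho=\rho_0(4+\rho_0)/5$, although $Y_{ij}$ is a function of $Y_{i-1,j-1}$ and $Y_{i+1,j+1}$.

(iii) The exponent in Theorem~\ref{thm:Sing} cannot be improved. For i.i.d.\ Gaussian entries and $|z|<1$, the value $s_k$ is of order $k/N$.

(iv) Condition (III) fails for matrices with a zero block of macroscopic size, such as the linearizations in \cite{CKMYZ,Han}. We do not know whether Theorem~\ref{thm:LLN} holds under (I) and (II) alone.

\section{Notation and tools}\label{sec:Tools}
Until Section~\ref{sec:Filter} we work under Assumption~\ref{ass}, with $N$ large. The positive constants $C,c$ do not depend on $N$, and may change from line to line. We write $a\lesssim b$ if $a\leq C_\epsilon N^\epsilon b$ for every $\epsilon>0$.

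\subsection{Real coordinates}
Write $X=\sum_{q\in Q}x_qe_q$, where the $x_q$ are the real and imaginary parts of the entries. Thus $|Q|=2N^2$, and each $e_q$ is a matrix unit or $\ii$ times a matrix unit. Join $p,q\in Q$ if their sites are equal or adjacent, and let $B_r(q)$ be the ball of radius $r$ about $q$. This graph has bounded degree. Hence $Q$ splits into at most $C$ {\em classes}, none containing two neighbors. The variables within one class are independent.

The covariance $\kappa_{qp}=\E x_qx_p$ vanishes unless $p\in B_1(q)$, so $\norm\kappa\leq C$. With $\partial_p=\partial/\partial x_p$, put
$$w_q=\sum_p\kappa_{qp}e_p,\qquad D_q=\sum_p\kappa_{qp}\partial_p.$$

\subsection{Hermitization}
For an $N$-by-$N$ matrix $B$ put $B^\sharp=\left[\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\right]$. Fix $z\neq0$ and put
$$A=X/\sqrt N-z,\qquad H=A^\sharp,\qquad E_p=e_p^\sharp,\qquad W_q=w_q^\sharp.$$
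Then $\partial_pH=N^{-1/2}E_p$ and $D_qH=N^{-1/2}W_q$. Let $\NNN(\eta)$ be the number of singular values of $A$ in $[0,\eta]$.

Let $I_q\subset\{1,\dots,2N\}$ be the set of indices of the nonzero rows of the matrices $E_p$, $p\in B_2(q)$. We use the following consequences of bounded degree without further comment.
\begin{itemize}
\item $|I_q|\leq C$, and each index lies in at most $CN$ of the sets $I_q$.
\item $W_q$ has bounded entries and is supported in $I_q\times I_q$.
\item For given $a,b$, we have $(W_q)_{ab}\neq0$ for at most $C$ values of $q$.
\end{itemize}

\subsection{Two lemmas}
\begin{Lemma}\label{lem:IBP}
Let $f:\RR^Q\to\CC$ be bounded and of class $C^2$, with bounded first derivatives. Suppose that $|\partial_p\partial_{p'}f|\leq M$ everywhere for all $p,p'\in B_2(q)$. Then $|\E x_qf-\E D_qf|\leq CM$.
\end{Lemma}
\proof Let $\mathbf x=(x_p)_{p\in Q}$, and let $\mathbf x^{(r)}$ be obtained by setting the coordinates in $B_r(q)$ to zero. Put $V=\sum_{p\in B_2(q)}|x_p|$. By Taylor's formula,
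$$f(\mathbf x)=f(\mathbf x^{(1)})+\sum_{p\in B_1(q)}x_p\,\partial_pf(\mathbf x^{(2)})+O(MV^2).$$
Multiply by $x_q$ and take expectations. The first term vanishes, since $x_q$ is centered and independent of $\mathbf x^{(1)}$. The variables in $B_1(q)$ are jointly independent of $\mathbf x^{(2)}$, so the second term gives $\sum_p\kappa_{qp}\E\partial_pf(\mathbf x^{(2)})$. Finally, $\partial_pf(\mathbf x^{(2)})=\partial_pf(\mathbf x)+O(MV)$. \qed

\begin{Lemma}\label{lem:Norms}
For each $q$ let $x'_q$ be a centered real function of $x_q$.

(i) If $|x'_q|\leq T$ for all $q$, then for all $\alpha\in\CC^Q$ and $t>0$,
$$\PP\Big(\Big|\sum_q\alpha_qx_q'\Big|>t\Big)\leq C\exp\big(-ct^2/(T^2\norm\alpha^2)\big).$$

(ii) $\E\norm{\sum_qx'_qe_q}\leq C\sqrt N\max_q(\E|x'_q|^4)^{1/4}$.

(iii) For $\mathbf t\in[0,1]^{2N}$ put $Z(\mathbf t)=N^{-1/2}\sum_q\big(\prod_{a\in I_q}t_a\big)x_qW_q$. Then $\E\sup_{\mathbf t}\norm{Z(\mathbf t)}\lesssim1$.
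\end{Lemma}
\proof For (i), apply Hoeffding's inequality in each class. For (ii), apply in each class the theorem of Lata{\l}a \cite{La}: a real matrix $M$ with independent centered entries satisfies
$$\E\norm M\leq C\Big(\max_i\big(\textstyle\sum_j\E M_{ij}^2\big)^{1/2}+\displaystyle\max_j\big(\textstyle\sum_i\E M_{ij}^2\big)^{1/2}+\big(\sum_{i,j}\E M_{ij}^4\big)^{1/4}\Big).$$

For (iii), note that $Z$ is affine in each $t_a$. So the supremum is attained at one of the $2^{2N}$ vertices of the cube. Let $x'_q$ be $x_q\one_{|x_q|\leq N^\epsilon}$ minus its mean. By (I), replacing $x_q$ by $x_q'$ changes the expected supremum by $O(1)$. For a unit vector $y$ we have $\sum_q|y^*W_qy|^2\leq C$. Hence, after the replacement,
$$\PP(|y^*Z(\mathbf t)y|>t)\leq C\exp(-ct^2N^{1-2\epsilon}).$$
A union bound over the vertices and over a $\frac14$-net of the unit sphere, of size $e^{CN}$, bounds the expected supremum by $CN^\epsilon$. \qed

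\section{Singular vectors of small singular values}\label{sec:Vectors}
We show that approximate null vectors of $A$ and $A^*$ are coupled by the noise, even after a small proportion of the entries is discarded. This is the only place where (III) and $z\neq0$ are used.

\begin{Proposition}\label{prop:Overlap}
For every $\gamma>0$ there are $\theta,c_*>0$ and events $\Omega=\Omega_N$, with $\PP(\Omega)\geq1-\gamma$ for large $N$, on which the following holds. If $u,v$ are unit vectors with $\norm{Au},\norm{A^*v}\leq|z|/4$, and $Q'\subset Q$ satisfies $|Q\setminus Q'|\leq\theta N^2$, then
$$\sum_{q\in Q'}|v^*w_qu|^2\geq c_*.$$
\end{Proposition}

\subsection{The event $\Omega$}
By Lemma~\ref{lem:Norms}(ii) there is $C_0$ with $\PP(\norm X>C_0\sqrt N)\leq\gamma/3$. Write $X=X'+X''$, where $X'$ is obtained by truncating the $x_q$ at a large constant and recentering. By (I) and the same lemma, we may choose the constant so that $\PP(\norm{X''}>|z|\sqrt N/32)\leq\gamma/3$. By Lemma~\ref{lem:Norms}(i) there is $c_1>0$ such that
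$$\PP\big(|y^*X'y|>|z|\sqrt N/8\big)\leq Ce^{-c_1N}\qquad\text{for each fixed $y$ with }\norm y\leq2.$$

Fix $0<\delta<\min(1/2,\,c_1/3,\,|z|/(24C_0))$. Let $\TTT_N$ and $c_2$ be the sets and the constant given by (III). Choose $L_0$ so large that the vectors in the unit ball with at most $N/L_0^2$ nonzero coordinates have a $\delta$-net $\mathcal S_N$ of size at most $e^{\delta N}$. Let $\Omega$ be the event that $\norm X\leq C_0\sqrt N$ and
$$|y^*Xy|\leq|z|\sqrt N/4\qquad\text{for all }y\in\TTT_N+\mathcal S_N\text{ with }\norm y\leq2.$$
By a union bound, $\PP(\Omega)\geq1-\gamma$ for large $N$.

For a unit vector $u$, let $u^L$ be obtained by setting to zero the coordinates of modulus greater than $L/\sqrt N$. There are at most $N/L^2$ of these.

\begin{Lemma}\label{lem:Far}
On $\Omega$, if $\norm u=1$, $|u^*Au|\leq|z|/4$ and $L\geq L_0$, then $u^L$ is at distance at least $\delta$ from $\TTT_N$.
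\end{Lemma}
\proof Otherwise $\norm{u-y}\leq2\delta$ for some $y\in\TTT_N+\mathcal S_N$, and $\norm y\leq2$. Then $|u^*Xu|/\sqrt N\leq|z|/4+6\delta C_0\leq|z|/2$. So $|u^*Au|\geq|z|/2$, a contradiction. \qed

\subsection{Proof of Proposition~\ref{prop:Overlap}}
Let $L_0<L_1<\dots<L_m$ be constants to be chosen. For some $r<m$ we have
$$\norm{u^{L_{r+1}}-u^{L_r}}^2+\norm{v^{L_{r+1}}-v^{L_r}}^2\leq2/m.$$
Define $\ell\in\CC^Q$ by $\ell_p=v^*e_pu$, so that $(\kappa\ell)_q=v^*w_qu$. Define $\ell'$ in the same way from $(u^{L_r},v^{L_r})$, and $\ell''$ from $(u^{L_{r+1}},v^{L_{r+1}})$. All three have norm at most $\sqrt2$. Moreover $|\ell'_p|\leq L_r^2/N$ and $\norm{\ell''-\ell'}\leq4/\sqrt m$.

Lemma~\ref{lem:Far} applies to both $u$ and $v$. So (III) gives, for large $N$,
$$\langle\kappa\ell',\ell'\rangle=\E|(v^{L_r})^*Xu^{L_r}|^2\geq c_2,$$
where the vectors are held fixed in the expectation.

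The vector $\ell-\ell''$ has at most $4N^2/L_{r+1}^2$ nonzero coordinates. So $\kappa(\ell-\ell'')$ has at most $CN^2/L_{r+1}^2$, and the restriction of $\ell'$ to them has norm at most $CL_r^2/L_{r+1}$. Similarly, the restriction of $\ell'$ to $Q\setminus Q'$ has norm at most $L_m^2\sqrt\theta$. Writing $\ell=\ell'+(\ell''-\ell')+(\ell-\ell'')$, we get
$$|\langle\kappa\ell,\ell'\one_{Q'}\rangle|\geq c_2-\frac C{\sqrt m}-\frac{CL_r^2}{L_{r+1}}-CL_m^2\sqrt\theta.$$
Neither $c_2$ nor $C$ depends on $m$, on $L_1,\dots,L_m$, or on $\theta$. Choose $m$ large, then $L_1,\dots,L_m$ successively large, and then $\theta$ small, so that the right side is at least $c_2/2$ for every $r<m$. The Cauchy--Schwarz inequality gives the result with $c_*=c_2^2/8$. \qed

\section{The main counting estimate}\label{sec:Count}
Fix $\gamma>0$, and let $\Omega$ and $\theta$ be as in Proposition~\ref{prop:Overlap}. Constants may depend on $\gamma$. Put $\eta_0=\min(1,|z|/4)$.

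\subsection{Cutoffs}\label{sub:Cutoffs}
For $s>0$ put $G(s)=(H-\ii s)^{-1}$, so that $|G(s)|=(H^2+s^2)^{-1/2}$. If $f$ and $F$ are functions on $\RR$ with $|f|\leq F$, and $P$ is an orthogonal projection, the spectral theorem gives
\begin{equation}\label{eq:Spectral}
|f(H)_{ab}|^2\leq F(H)_{aa}F(H)_{bb},\qquad\norm{Pf(H)P}_1\leq\Tr PF(H)P,
\end{equation}
where $\norm\cdot_1$ is the trace norm.

Fix $\eta\in[N^{-1},\eta_0]$ and $\Lambda\in[1,N^{1/4}]$. Put
$$R=\int_\eta^\infty(H^2+s^2)^{-1}ds=\int_\eta^\infty\Im G(s)\,\frac{ds}s,\qquad g_a=R_{aa}.$$
The scalar integral equals $\arctan(|\lambda|/\eta)/|\lambda|$ at an eigenvalue $\lambda$. Hence
\begin{equation}\label{eq:R}
|G(s)|\leq R\quad(s\geq\eta),\qquad R\leq\tfrac\pi2|G(\eta)|,\qquad R\leq1/\eta.
\end{equation}

Fix a smooth function $\psi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\chi_q=\prod_{a\in I_q}\psi(g_a/\Lambda),\qquad Z=N^{-1/2}\sum_q\chi_qx_qW_q.$$
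Lemma~\ref{lem:Norms}(iii) gives $\E\norm Z\lesssim1$. Call an index $a$ {\em tame} at a point of $\RR^Q$ if $g_a\leq2\Lambda$ there. If some index in $I_q$ is not tame, then $\chi_q$ vanishes near that point.

At most $\Tr R/\Lambda$ indices have $g_a>\Lambda$, so
\begin{equation}\label{eq:Bad}
|\{q:\chi_q<1\}|\leq CN\Tr R/\Lambda.
\end{equation}
Let $\GGG(\eta,\Lambda)$ be the event that $\Omega$ occurs and $|\{q:\chi_q<1\}|\leq\theta N^2$.

\begin{Lemma}\label{lem:Deriv}
Consider a point at which all indices in $I_q$ are tame. Let $\partial^r$ be a partial derivative of order $r\leq2$ in the variables $x_p$, $p\in B_2(q)$. Then
$$|\partial^rG_{ab}(s)|\leq C\Lambda(\Lambda/\sqrt N)^r\quad(a,b\text{ tame},\ s\geq\eta),$$
and $|\partial^r\chi_{q'}|\lesssim(\Lambda/\sqrt N)^r$ for every $q'\in Q$.
\end{Lemma}
\proof By \eqref{eq:Spectral} and \eqref{eq:R}, the entries of $G(s)$ between tame indices are at most $2\Lambda$ in modulus. Now $\partial_pG=-N^{-1/2}GE_pG$, and $E_p$ has two nonzero entries, both in $I_q\times I_q$. This gives the first bound.

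Let $r\geq1$ and let $a$ be tame. In the integral defining $g_a$, use the first bound for $s\leq1$, and use $\norm{G(s)}\leq1/s$ for $s\geq1$. This gives $|\partial^rg_a|\leq C(\log N)\Lambda(\Lambda/\sqrt N)^r$. The second bound follows by the chain rule, since $\psi(g_a/\Lambda)$ vanishes near points where $a$ is not tame. \qed

\begin{Proposition}\label{prop:Count}
(i) If $\Lambda\leq N\eta$, then
$$\E\Big[\Big(\frac{\NNN(\eta)}{N\eta}\Big)^3\one_{\GGG(\eta,\Lambda)}\Big]\lesssim\Lambda^2.$$
(ii) If $N^{-1/5}\leq\eta\leq\eta_0$, then $\E[(\NNN(\eta)/N)^3\one_\Omega]\leq C\eta$.
\end{Proposition}
\noindent The proof takes up the next three subsections. Write $G=G(\eta)$, and put
$$S=\frac1N\sum_q\chi_qW_qGW_q,\qquad f_q=\chi_q\Tr(W_qGS^*).$$
The factor $S^*$ is there to make the main term positive, whatever the pattern of correlations.

\subsection{Integration by parts}
We have $N^{-1/2}\sum_qx_qf_q=\Tr(ZGS^*)$, and
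\begin{equation}\label{eq:fq}
f_q=\frac1N\sum_{q'}\sum_{a,b,c,d,e}\chi_q\chi_{q'}\,(W_q)_{ca}\,G_{ab}\,(W_{q'})_{bd}\,(G^*)_{de}\,(W_{q'})_{ec}.
\end{equation}
A term can be nonzero only if $a,c\in I_q$ and $b,c,d,e\in I_{q'}$. Thus $I_{q'}$ meets $I_q$, and there are $O(N)$ terms. Each term vanishes locally unless all indices in $I_q\cup I_{q'}$ are tame.

By Lemma~\ref{lem:Deriv}, the second derivatives of $f_q$ in the variables of $B_2(q)$ are therefore $\lesssim\Lambda^4/N$, uniformly on $\RR^Q$. Lemma~\ref{lem:IBP} gives
$$\Big|\E\Tr(ZGS^*)-N^{-1/2}\sum_q\E D_qf_q\Big|\lesssim N^{1/2}\Lambda^4.$$

The terms of $N^{-1/2}\sum_qD_qf_q$ in which $D_q$ falls on the factor $G_{ab}$ of \eqref{eq:fq} add up to
$$-\frac1N\sum_q\chi_q\Tr(W_qGW_qGS^*)=-\Tr(SGS^*).$$

By Lemma~\ref{lem:Deriv}, the remaining terms are $\lesssim N^{-2}\Lambda^2\sum|G_{ab}|$ in total. Here the sum runs over $(q,q',a,b,c)$ with $(W_q)_{ca}\neq0$, with $b,c\in I_{q'}$, and with $b$ tame. There are $O(N^2)$ choices of $(q',b,c)$. For each of them, every $a$ occurs for $O(1)$ values of $q$. Since $G^*G=\Im G/\eta$,
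$$\sum_a|G_{ab}|\leq(2N\,\Im G_{bb}/\eta)^{1/2}\leq2(N\Lambda/\eta)^{1/2}.$$
So the remaining terms are $\lesssim N\Lambda^{5/2}(N\eta)^{-1/2}$. We conclude that
\begin{equation}\label{eq:Main}
\big|\E\Tr(SGS^*)+\E\Tr(ZGS^*)\big|\lesssim N\Lambda^2\Big(\sqrt{\frac\Lambda{N\eta}}+\frac{\Lambda^2}{\sqrt N}\Big).
\end{equation}

\subsection{Positivity}
We have $\Im\Tr(SGS^*)=\Tr(S(\Im G)S^*)\geq0$ at every point. Put $n=\NNN(\eta)$. Let $v_k$ and $u_k$, $k\leq n$, be orthonormal left and right singular vectors of $A$ for the singular values in $[0,\eta]$. The vectors $y_k=(v_k,0)$ and $(0,u_k)$ are eigenvectors of $\Im G=\eta(H^2+\eta^2)^{-1}$, with eigenvalues at least $1/(2\eta)$.

Since $\Im S=N^{-1}\sum_q\chi_qW_q(\Im G)W_q$, Proposition~\ref{prop:Overlap} gives, on $\GGG(\eta,\Lambda)$,
$$\norm{Sy_k}\geq y_k^*(\Im S)y_k\geq\frac1{2N\eta}\sum_{l\leq n}\sum_q\chi_q|v_k^*w_qu_l|^2\geq\frac{c_*n}{2N\eta}.$$
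Therefore
\begin{equation}\label{eq:Pos}
\Im\Tr(SGS^*)\geq\frac1{2\eta}\sum_{k\leq n}\norm{Sy_k}^2\geq cN\Big(\frac{\NNN(\eta)}{N\eta}\Big)^3\one_{\GGG(\eta,\Lambda)}.
\end{equation}

\subsection{Completion of the proof of Proposition~\ref{prop:Count}}
Every row and every column of $S$ has $\ell^1$-norm at most $C\Lambda$. Hence $\norm S\leq C\Lambda$. Let $P$ be the coordinate projection onto the tame indices. Then $Z=ZP$ and $S^*=PS^*$. By \eqref{eq:Spectral} and \eqref{eq:R},
$$|\Tr(ZGS^*)|\leq\norm Z\,\norm S\,\Tr PRP\leq CN\Lambda^2\norm Z.$$
Together with \eqref{eq:Main}, \eqref{eq:Pos} and $\E\norm Z\lesssim1$, this proves (i).

For (ii) take $\Lambda=1/\eta$. By \eqref{eq:R} every $\chi_q$ equals $1$, so $\GGG(\eta,\Lambda)=\Omega$. The bracket in \eqref{eq:Main} is at most $2N^{-1/10}$. Also $\E\norm Z_\HS\leq C\sqrt N$, so
$$\E|\Tr(ZGS^*)|\leq\sqrt{2N}\;\E\big[\norm Z_\HS\norm G\norm S\big]\leq CN\Lambda^2.$$
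Now \eqref{eq:Pos} gives $\E[(\NNN(\eta)/N\eta)^3\one_\Omega]\leq C\eta^{-2}$, which is (ii). \qed

\subsection{Descent through the scales}\label{sub:Descent}
Part (i) turns a bound $\Lambda$ into a bound of order $\Lambda^{2/3}$, and so can be iterated. Fix $0<\alpha\leq1/60$, and put $\Lambda=N^{5\alpha/4}$ and $\eta_j=2^{-j}\eta_0$. Let $\eta_*=\eta_{j_*}$ be the member of this sequence in $[N^{-1+2\alpha},2N^{-1+2\alpha})$.

\begin{Lemma}\label{lem:Descent}
With probability at least $1-\gamma-o(1)$, the event $\GGG(\eta_*,\Lambda)$ occurs and $\NNN(\eta_j)\leq N^{1+\alpha}\eta_j$ for all $j\leq j_*$.
\end{Lemma}
\proof Let $\EEE_j$ be the event that $\Omega$ occurs and $\NNN(\eta_i)\leq N^{1+\alpha}\eta_i$ for all $i\leq j$. For large $N$ we have $\EEE_0=\Omega$.

Let $1\leq j\leq j_*$. On $\EEE_{j-1}$ we have $\NNN(\eta_j)\leq\NNN(\eta_{j-1})\leq2N^{1+\alpha}\eta_j$. By \eqref{eq:R}, the matrix $R$ formed at scale $\eta_j$ then satisfies
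$$\Tr R\leq C\Big(N+\sum_{i\leq j}\frac{\NNN(\eta_i)}{\eta_i}\Big)\leq CN^{1+\alpha}\log N.$$
So \eqref{eq:Bad} gives $\EEE_{j-1}\subset\GGG(\eta_j,\Lambda)$. By Proposition~\ref{prop:Count}(i) and Markov's inequality,
$$\PP(\EEE_{j-1}\setminus\EEE_j)\lesssim\Lambda^2N^{-3\alpha}=N^{-\alpha/2}.$$
Summing over the $O(\log N)$ values of $j$ proves the lemma. \qed

\section{Completion of the proof of Theorem~\ref{thm:Sing}}\label{sec:Least}
Keep the notation of \S\ref{sub:Descent}. In this section $R$, $\chi_q$, $Z$ and tameness refer to the parameters $(\eta_*,\Lambda)$, and $\eta$ denotes the smaller scale $N^{-1-5\alpha}$.

\subsection{The test function}
Put
$$\phi(\lambda)=\arctan\frac\lambda\eta-\arctan\frac\lambda{\eta_*}=\int_\eta^{\eta_*}\Re\frac1{\lambda-\ii s}\,ds,\qquad F(\lambda)=\frac1{\sqrt{\lambda^2+\eta_*^2}}.$$
Then $F(H)\leq R$ by \eqref{eq:R}, and $|\phi(\lambda)|\leq\arctan(\eta_*/|\lambda|)\leq\frac\pi2\eta_*F(\lambda)$. Let $\phi[\lambda,\lambda']$ be the divided difference $(\phi(\lambda)-\phi(\lambda'))/(\lambda-\lambda')$, equal to $\phi'(\lambda)$ when $\lambda=\lambda'$.

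\begin{Lemma}\label{lem:Divided}
$\phi[\lambda,\lambda']\geq(2\eta)^{-1}\one_{|\lambda|,|\lambda'|\leq\eta}-C\eta_*F(\lambda)F(\lambda')$.
\end{Lemma}
\proof Suppose first that $|\lambda|,|\lambda'|\leq2\eta_*$. The first arctangent is increasing, with derivative at least $1/(2\eta)$ on $[-\eta,\eta]$. The second has derivative at most $1/\eta_*\leq5\eta_*F(\lambda)F(\lambda')$.

Next, if $|\lambda|\leq\eta_*$ and $|\lambda'|\geq2\eta_*$, then $|\phi[\lambda,\lambda']|\leq2\pi/|\lambda'|\leq C\eta_*F(\lambda)F(\lambda')$. The case with $\lambda$ and $\lambda'$ exchanged is the same.

Finally, if $|\lambda|,|\lambda'|\geq\eta_*$, the integral formula gives $|\phi[\lambda,\lambda']|\leq\eta_*/|\lambda\lambda'|\leq2\eta_*F(\lambda)F(\lambda')$. \qed

\subsection{The smallest singular value}
Put $\Phi=\phi(H)$ and $f_q=\chi_q\Tr(W_q\Phi)$. Then $N^{-1/2}\sum_qx_qf_q=\Tr(Z\Phi)$. With $P$ the projection onto the tame indices, \eqref{eq:Spectral} gives
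\begin{equation}\label{eq:L1}
\E|\Tr(Z\Phi)|\leq C\eta_*\E\big[\norm Z\Tr PRP\big]\lesssim N\eta_*\Lambda.
\end{equation}

Put $\Lambda'=\Lambda\eta_*/\eta\leq2N^{33\alpha/4}$. For $\eta\leq s\leq\eta_*$ we have $|G(s)|\leq(\eta_*/\eta)R$. So the entries of $G(s)$ between tame indices are at most $2\Lambda'$ in modulus. As in Lemma~\ref{lem:Deriv}, at points where all indices in $I_q$ are tame,
$$|\partial^r\Phi_{ab}|\leq C\eta_*\Lambda'(\Lambda'/\sqrt N)^r\qquad(a,b\in I_q,\ r\leq2).$$
The second derivatives of $f_q$ in the variables of $B_2(q)$ are thus $\lesssim\eta_*\Lambda'^3/N$ everywhere. Since $\Lambda'^3\leq C\sqrt N$, Lemma~\ref{lem:IBP} gives
\begin{equation}\label{eq:L2}
\Big|\E\Tr(Z\Phi)-N^{-1/2}\sum_q\E D_qf_q\Big|\lesssim N\eta_*.
\end{equation}

By \eqref{eq:Spectral}, $|\Phi_{ab}|\leq C\eta_*\Lambda$ for tame $a,b$. So the terms in which $D_q$ falls on the cutoff satisfy
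\begin{equation}\label{eq:L3}
N^{-1/2}\sum_q|D_q\chi_q|\,|\Tr(W_q\Phi)|\lesssim N\eta_*\Lambda^2.
\end{equation}

For the other terms, let $(\lambda_k,y_k)$ be the eigenvalues and orthonormal eigenvectors of $H$. Let $\Pi$ be the spectral projection of $H$ for $[-\eta,\eta]$. The formula for the derivative of a matrix function and Lemma~\ref{lem:Divided} give
\begin{align*}
\sqrt N\,\Tr(W_qD_q\Phi)&=\sum_{k,l}\phi[\lambda_k,\lambda_l]\,|y_k^*W_qy_l|^2\\
&\geq\frac{\norm{\Pi W_q\Pi}_\HS^2}{2\eta}-C\eta_*\Tr\big(W_qF(H)W_qF(H)\big).
\end{align*}
The last trace is at most $C\Lambda^2$ when $\chi_q\neq0$. Combining this with \eqref{eq:L1}--\eqref{eq:L3}, we obtain
$$\frac1{N\eta}\,\E\sum_q\chi_q\norm{\Pi W_q\Pi}_\HS^2\lesssim N\eta_*\Lambda^2.$$

Suppose that $s_1\leq\eta$, with left and right singular vectors $v$ and $u$. Then $(v,0)$ and $(0,u)$ lie in the range of $\Pi$, so $\norm{\Pi W_q\Pi}_\HS\geq|v^*w_qu|$. On $\GGG(\eta_*,\Lambda)$ the sum over $q$ is then at least $c_*$, by Proposition~\ref{prop:Overlap}. Hence
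\begin{equation}\label{eq:Least}
\PP\big(\{s_1\leq\eta\}\cap\GGG(\eta_*,\Lambda)\big)\lesssim N^2\eta\,\eta_*\Lambda^2\leq2N^{-\alpha/2}.
\end{equation}

\subsection{Conclusion}
Take $\alpha=\min(\epsilon/9,1/60)$. By Lemma~\ref{lem:Descent} and \eqref{eq:Least}, the following hold together with probability at least $1-\gamma-o(1)$:
\begin{itemize}
\item $\NNN(t)=0$ for $t\leq\eta$;
\item $\NNN(t)\leq\NNN(\eta_*)\leq2N^{3\alpha}\leq2N^{1+8\alpha}t$ for $\eta\leq t\leq\eta_*$;
\item $\NNN(t)\leq2N^{1+\alpha}t$ for $t\geq\eta_*$.
\end{itemize}
For large $N$ this gives $k\leq\NNN(s_k)\leq N^{1+\epsilon}s_k$ for all $k$. Since $\gamma$ is arbitrary, Theorem~\ref{thm:Sing} follows. \qed

\section{Proofs of Theorems~\ref{thm:LLN} and \ref{thm:Univ}}\label{sec:LLN}
\subsection{Regularized potentials}
For $\eta\geq0$ put
$$U_\eta^X(z)=\frac1{2N}\sum_{k=1}^N\log(s_k^2+\eta^2)=\frac1{2N}\log|\det(H-\ii\eta)|.$$
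In particular $U_0^X(z)=\int\log|\lambda-z|\,\mu_N(d\lambda)$.

\begin{Lemma}\label{lem:UI}
For $z\neq0$ and $\epsilon>0$,
$$\lim_{\eta\downarrow0}\limsup_{N\to\infty}\PP\big(|U_\eta^X(z)-U_0^X(z)|>\epsilon\big)=0.$$
\end{Lemma}
\proof We have
$$0\leq U_\eta^X-U_0^X=\int_{s_1}^\infty\frac{\NNN(t)}N\,\frac{\eta^2\,dt}{t(t^2+\eta^2)}.$$
Proposition~\ref{prop:Count}(ii) and the monotonicity of $\NNN$ give, for all $t>0$,
$$\E[\NNN(t)\one_\Omega]\leq CN\max(t,N^{-1/5})^{1/3}.$$
So the expectation of the integral over the event $\Omega\cap\{s_1\geq N^{-2}\}$ is at most $C(N^{-1/15}\log N+\eta^{1/3})$. By Theorem~\ref{thm:Sing} this event has probability at least $1-\gamma-o(1)$. Apply Markov's inequality, and let $N\to\infty$, $\eta\to0$ and $\gamma\to0$ in that order. \qed

Let $\Gamma=\sum_q\xi_qe_q$, where $(\xi_q)$ is a centered real Gaussian vector with the covariance $\kappa$ of $X$. Put $m_N=\E U_\eta^\Gamma(z)$.

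\begin{Lemma}\label{lem:Compare}
Fix $z$ and $\eta>0$. If $X'$ satisfies (I) and (II), and $d(X,X')\to0$, then $U_\eta^{X'}(z)-m_N$ tends to $0$ both in probability and in expectation.
\end{Lemma}
\proof Regard $U_\eta$ as a function on $\RR^Q$. Then $\partial_pU_\eta=\frac12N^{-3/2}\Re\Tr(G(\eta)E_p)$. Its partial derivatives of order $r=1,2,3$ are therefore $O(N^{-1-r/2})$. The same is true of $\Psi=f(U_\eta-m_N)$, for any $f$ whose first three derivatives are bounded.

Take $X'$ independent of $\Gamma$, with real coordinates $x'_q$ and covariance $\kappa'$. Put $X_t=\sqrt tX'+\sqrt{1-t}\,\Gamma$. For $0<t<1$,
$$\frac d{dt}\E\Psi(X_t)=\frac12\sum_q\E\Big[\Big(\frac{x_q'}{\sqrt t}-\frac{\xi_q}{\sqrt{1-t}}\Big)\partial_q\Psi(X_t)\Big].$$
Apply Lemma~\ref{lem:IBP}, which uses only (I) and (II), to the $x'_q$. Apply Gaussian integration by parts to the $\xi_q$. The right side becomes
$$\frac12\sum_{p,q}(\kappa'_{qp}-\kappa_{qp})\,\E\partial_p\partial_q\Psi(X_t)+O(N^{-1/2})=O\big(d(X,X')+N^{-1/2}\big).$$
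Thus $\E\Psi(X')-\E\Psi(\Gamma)\to0$. Since $\norm\kappa\leq C$ and $\norm{\nabla U_\eta}^2\leq C/N$, the Gaussian Poincar\'e inequality shows that $U_\eta^\Gamma(z)$ has variance $O(1/N)$. The choices $f(t)=t$ and $f(t)=t^2/(1+t^2)$ now give the two claims. \qed

\subsection{Passage to the eigenvalues}
In the setting of Theorem~\ref{thm:Univ}, the two lemmas show that $U_0^X(z)-U_0^{X'}(z)\to0$ in probability for every $z\neq0$.

In the setting of Theorem~\ref{thm:LLN}, the moments of the expected spectral distribution of $A^*A$ converge to those of the bounded operator $|x-z|^2$. Hence $\E U_\eta^X(z)\to\frac12\tau\log(|x-z|^2+\eta^2)$. By Lemma~\ref{lem:Compare} with $X'=X$, the variable $U_\eta^X(z)$ has the same limit in probability. Lemma~\ref{lem:UI} and \eqref{eq:Brown} then give
$$U_0^X(z)\to\int\log|\lambda-z|\,\mu_x(d\lambda)$$
in probability, for almost every $z$.

The rest is the standard argument of \cite{TV}. By Schur's inequality,
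$$\E\int|\lambda|^2\mu_N(d\lambda)\leq N^{-2}\E\norm X_\HS^2\leq C.$$
For a disc $D$ we have $\int_D\log^2|\lambda-z|\,d^2z\leq C_D(1+|\lambda|^2)$. So $U_0^X$ is bounded in $L^2(\PP\otimes d^2z|_D)$, and both convergences above hold in $L^1(\PP\otimes d^2z|_D)$. For smooth compactly supported $\phi$,
$$\int\phi\,d\mu_N=\frac1{2\pi}\int\Delta\phi(z)\,U_0^X(z)\,d^2z.$$
This proves both theorems for such $\phi$. The second moment bound gives tightness, and with it the result for all bounded continuous $\phi$. \qed

\section{Proof of Theorem~\ref{thm:Filter}}\label{sec:Filter}
\subsection{Reduction to a Gaussian matrix}
Let $\Xi$ have i.i.d.\ standard real Gaussian entries, and let $J$ be the cyclic shift on $\CC^N$, which sends the $k$-th basis vector to the $(k+1)$-th. Put
$$Y'=\tfrac12\sqrt{1+\rho}\,(\Xi+\Xi^T)+\tfrac12\sqrt{1-\rho}\,(\Xi-\Xi^T),\qquad X'=\sum_{a,b}h(a,b)J^aY'J^b.$$
Both $X$ and $X'$ satisfy (I) and (II). Their covariances differ only through the diagonal and the boundary, so $d(X,X')=O(1/N)$.

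The pair $(\Xi/\sqrt N,J)$ converges in $*$-moments to a circular element and a Haar unitary which are $*$-free \cite{Vo,CS}. Hence $X'/\sqrt N$ converges in $*$-moments to the element $x$ of \eqref{eq:x}. By Theorems~\ref{thm:LLN} and \ref{thm:Univ} and \S\ref{rem:Model}(iii), the convergence of $\mu_N$ will follow once (III) is checked for $X'$.

\subsection{Nondegeneracy}
Given $\delta$, consider the vectors in the unit ball with at most $\delta'N$ nonzero discrete Fourier coefficients. For small $\delta'$ they have a $\delta/2$-net $\TTT_N$ of size at most $e^{\delta N}$.

Let $u,v$ be as in (III). Let $U$ and $V$ be the unitary Fourier transforms of $u$ and $\bar v$, viewed as functions on the $N$-th roots of unity. Apart from its $\lfloor\delta'N\rfloor$ largest values, $|U|^2$ has total mass at least $\delta^2/4$ and is at most $1/(\delta'N)$. Hence $|U|^2\geq c_1/N$ on a set of at least $c_1N$ frequencies, where $c_1=\delta^2\delta'/8$. The same holds for $V$. Below, constants depend only on $\delta$, $h$ and $\rho$.

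We have $v^*X'u=\sum_{k,l}\beta_{kl}Y'_{kl}$, where $\beta_{kl}=\sum_{a,b}h(a,b)\bar v_{k+a}u_{l-b}$, with indices taken modulo $N$. The Fourier transform of $\beta$ is
$$\hat\beta(\xi,\zeta)=\hat h(\xi,\bar\zeta)V(\xi)U(\zeta),$$
and
$$\E|v^*X'u|^2=\norm\beta_\HS^2+\rho\sum_{k,l}\beta_{kl}\bar\beta_{lk}.$$
The zero set of $\hat h$ is null. So for some $t>0$ and all large $N$, there are at least $c_1^2N^2/2$ pairs $(\xi,\zeta)$ with
\begin{equation}\label{eq:Pairs}
|V(\xi)|^2\geq c_1/N,\qquad|U(\zeta)|^2\geq c_1/N,\qquad|\hat h(\xi,\bar\zeta)|\geq t.
\end{equation}
Thus $\norm\beta_\HS\geq c$. This proves (III) when $|\rho|<1$, since the variance is at least $(1-|\rho|)\norm\beta_\HS^2$.

Let $\rho=1$. The variance is now $\frac12\norm{\hat\beta+\hat\beta^T}_\HS^2$. Since $\hat h(\xi,\bar\xi)$ has finitely many zeros, we may add the requirement $|\hat h(\xi,\bar\xi)|\geq t$ to \eqref{eq:Pairs}. Divide the circle into finitely many arcs, so short that $\hat h(\xi,\bar\zeta)$ varies by at most $t/4$ on any product of two of them. Some product $O\times O'$ of arcs contains at least $cN^2$ of our pairs. Denote restrictions by subscripts. Then
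$$\norm{\hat\beta_{O\times O'}}_\HS\geq c_3,\qquad\norm{V_O}\geq c_3,\qquad|\hat h(\xi_0,\bar\xi_0)|\geq t$$
for some $c_3>0$ and some $\xi_0\in O$.

If $\norm{U_O}\leq c_3/(2\max|\hat h|)$, then $\norm{(\hat\beta^T)_{O\times O'}}_\HS\leq c_3/2$. In that case $\norm{\hat\beta+\hat\beta^T}_\HS\geq c_3/2$.

Otherwise we restrict to $O\times O$ and replace $\hat h$ by $\hat h(\xi_0,\bar\xi_0)$. We have
$$\norm{V_O\otimes U_O+U_O\otimes V_O}^2=2\norm{V_O}^2\norm{U_O}^2+2|\langle V_O,U_O\rangle|^2.$$
Therefore $\norm{\hat\beta+\hat\beta^T}_\HS\geq(\sqrt2-\frac12)\,t\,\norm{V_O}\norm{U_O}\geq c$. So (III) holds in both cases.

\subsection{The color equations}
Identify the von Neumann algebra of $w$ with $L^\infty(S^1)$, and give $S^1$ the uniform probability measure. By freeness, $x^\sharp$ is semicircular over the algebra $M_2(L^\infty(S^1))$; see \cite[Chaps.~9, 10]{MS}. Its covariance map is
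$$\Sigma[g](\xi)=\int\begin{bmatrix}|\hat h(\xi,\zeta)|^2g_{22}(\zeta)&\rho\,\hat h(\xi,\zeta)\hat h(\zeta,\xi)g_{21}(\zeta)\\[2pt]\rho\,\overline{\hat h(\xi,\zeta)\hat h(\zeta,\xi)}\,g_{12}(\zeta)&|\hat h(\zeta,\xi)|^2g_{11}(\zeta)\end{bmatrix}d\zeta.$$
Let $g$ be the conditional expectation of $((x-z)^\sharp-\ii\eta)^{-1}$ onto this algebra, where $\eta>0$. It satisfies
\begin{equation}\label{eq:Color}
g(\xi)=-\left(\begin{bmatrix}\ii\eta&z\\\bar z&\ii\eta\end{bmatrix}+\sigma(\xi)\right)^{-1},\qquad\sigma=\Sigma[g].
\end{equation}
By \cite[Thm.~2.1]{HRS}, this system has exactly one solution with $\Im g$ positive and invertible. It is the nonhermitian counterpart of the color equations of \cite{AZ}.

\subsection{Semi-algebraicity}
The entries of $\sigma$ are trigonometric polynomials of degree bounded in terms of $h$, and $\Im\sigma\geq0$. For any such $\sigma$, the first equation of \eqref{eq:Color} defines a rational function $g$ of $\xi$ with no poles on $S^1$, and $\Im g>0$.

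Each Fourier coefficient of $g$ is a sum of residues at the poles inside the circle. It is therefore a semi-algebraic function of $z$, $\eta$ and the coefficients of $\sigma$. The second equation of \eqref{eq:Color} involves only finitely many of these Fourier coefficients. By uniqueness and the Tarski--Seidenberg theorem \cite{BCR}, the solution $\sigma$ is a semi-algebraic function of $(z,\eta)$. Hence so is $\int g_{12}\,d\xi$.

Differentiation gives
$$-\int g_{12}\,d\xi=\partial_{\bar z}\,\tau\log(|x-z|^2+\eta^2).$$
As $\eta\downarrow0$, the subharmonic functions $\tau\log(|x-z|^2+\eta^2)$ decrease to twice the potential \eqref{eq:Brown}. Their gradients therefore converge in $L^1_{\mathrm{loc}}$ \cite[Thm.~3.2.13]{Ho}. So $-\int g_{12}\,d\xi$ converges in $L^1_{\mathrm{loc}}$ to the complex conjugate of the Cauchy transform of $\mu_x$.

For each $z$, the real and imaginary parts of a semi-algebraic function of $\eta$ have limits in $[-\infty,\infty]$ as $\eta\downarrow0$. These limits are semi-algebraic in $z$ on the set where they are finite \cite{BCR}. They agree almost everywhere with the limit in $L^1_{\mathrm{loc}}$. This completes the proof of Theorem~\ref{thm:Filter}. \qed

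\begin{thebibliography}{99}
\bibitem{Ad} R. Adamczak, On the Marchenko--Pastur and circular laws for some classes of random matrices with dependent entries, Electron. J. Probab. 16 (2011).
\bibitem{ACW} R. Adamczak, D. Chafa\"{\i} and P. Wolff, Circular law for random matrices with exchangeable entries, Random Structures Algorithms 48 (2016).
\bibitem{AEK} O. Ajanki, L. Erd\H{o}s and T. Kr\"uger, Stability of the matrix Dyson equation and random matrices with correlations, Probab. Theory Related Fields 173 (2019).
\bibitem{AK} J. Alt and T. Kr\"uger, Inhomogeneous circular law for correlated matrices, J. Funct. Anal. 281 (2021).
\bibitem{AZ} G. Anderson and O. Zeitouni, A law of large numbers for finite-range dependent random matrices, Comm. Pure Appl. Math. 61 (2008).
\bibitem{Bai} Z. D. Bai, Circular law, Ann. Probab. 25 (1997).
\bibitem{BM} M. Banna and T. Mai, H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information, J. Funct. Anal. 279 (2020).
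\bibitem{BMP} M. Banna, F. Merlev\`ede and M. Peligrad, On the limiting spectral distribution for a large class of symmetric random matrices with correlated entries, Stochastic Process. Appl. 125 (2015).
\bibitem{BL} P. Biane and F. Lehner, Computation of some examples of Brown's spectral measure in free probability, Colloq. Math. 90 (2001).
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\em Real Algebraic Geometry}, Springer, 1998.
\bibitem{BC} C. Bordenave and D. Chafa\"{\i}, Around the circular law, Probab. Surv. 9 (2012).
\bibitem{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan and P. Zhong, Brown measures and spectral convergence for arbitrary GUE polynomials, arXiv:2611.12785.
\bibitem{CS} B. Collins and P. \'Sniady, Integration with respect to the Haar measure on unitary, orthogonal and symplectic group, Comm. Math. Phys. 264 (2006).
\bibitem{Cook} N. Cook, Lower bounds for the smallest singular value of structured random matrices, Ann. Probab. 46 (2018).
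\bibitem{CHNR} N. Cook, W. Hachem, J. Najim and D. Renfrew, Non-Hermitian random matrices with a variance profile (I), Electron. J. Probab. 23 (2018).
\bibitem{EKS} L. Erd\H{o}s, T. Kr\"uger and D. Schr\"oder, Random matrices with slow correlation decay, Forum Math. Sigma 7 (2019).
\bibitem{Gi} V. L. Girko, The circular law, Teor. Veroyatnost. i Primenen. 29 (1984).
\bibitem{Gi2} V. L. Girko, The elliptic law, Teor. Veroyatnost. i Primenen. 30 (1985).
\bibitem{Han} Y. Han, Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints, arXiv:2611.20657.
\bibitem{HS} Y. Han and Z. Song, A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices, arXiv:2611.25547.
\bibitem{HRS} J. W. Helton, R. Rashidi Far and R. Speicher, Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints, Int. Math. Res. Not. (2007).
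\bibitem{Ho} L. H\"ormander, {\em Notions of Convexity}, Birkh\"auser, 1994.
\bibitem{KKP} A. Khorunzhy, B. Khoruzhenko and L. Pastur, Asymptotic properties of large random matrices with independent entries, J. Math. Phys. 37 (1996).
\bibitem{La} R. Lata{\l}a, Some estimates of norms of random matrices, Proc. Amer. Math. Soc. 133 (2005).
\bibitem{MS} J. Mingo and R. Speicher, {\em Free Probability and Random Matrices}, Springer, 2017.
\bibitem{Na} A. Naumov, Elliptic law for real random matrices, arXiv:1201.1639.
\bibitem{NO} H. Nguyen and S. O'Rourke, The elliptic law, Int. Math. Res. Not. (2015).
\bibitem{NO2} H. Nguyen and S. O'Rourke, On the concentration of random multilinear forms and the universality of random block matrices, Probab. Theory Related Fields 162 (2015).
\bibitem{RV} M. Rudelson and R. Vershynin, The Littlewood--Offord problem and invertibility of random matrices, Adv. Math. 218 (2008).
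\bibitem{SS} J. Schenker and H. Schulz-Baldes, Semicircle law and freeness for random matrices with symmetries or correlations, Math. Res. Lett. 12 (2005).
\bibitem{St} C. Stein, A bound for the error in the normal approximation to the distribution of a sum of dependent random variables, Proc. Sixth Berkeley Symp., vol.~2 (1972).
\bibitem{TV} T. Tao and V. Vu, with an appendix by M. Krishnapur, Random matrices: universality of ESDs and the circular law, Ann. Probab. 38 (2010).
\bibitem{Vo} D. Voiculescu, Limit laws for random matrices and free products, Invent. Math. 104 (1991).
\end{thebibliography}
\end{document}
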